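\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\IP}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}

\title{Groups of quasi-polynomial growth are virtually nilpotent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated group of growth at most $\exp((\log r)^A)$, for any constant $A$, is virtually nilpotent. It suffices that a single large ball is this small, and $A$ may increase slowly with its radius. This establishes Grigorchuk's gap conjecture, and the weak gap conjecture of Ron-George and Yadin, throughout the quasi-polynomial range. The proof also shows that every connected Cayley graph of a non-abelian finite simple group $G$ has diameter at most $\exp((\log|G|)^{o(1)})$.
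\end{abstract}

\maketitle

\section{Introduction}

By Gromov's theorem \cite{Gromov}, polynomial growth forces a finitely generated group to be virtually nilpotent. Grigorchuk constructed groups of intermediate growth \cite{Gri84}, and later conjectured \cite{Gri90} that Gromov's conclusion persists for growth at most $\exp(r^\alpha)$ with $\alpha<\frac12$. This is known for residually nilpotent groups, and with a smaller exponent for residually solvable groups, see \cite{Wilson}. For residually finite groups, a version with some positive exponent would follow from Babai's conjecture on finite simple groups \cite{EMST}. For arbitrary groups, the best published result known to us is that of Shalom and Tao \cite{ST}, which covers growth up to $r^{c(\log\log r)^c}$ for a small $c>0$.

The hard step in Gromov's proof is to find a \emph{virtual homomorphism}, meaning a non-trivial homomorphism from a finite index subgroup to $\Z$. Following a suggestion of Karlsson, Ron-George and Yadin \cite{RY} showed that one exists exactly when the group has a Banach metric with a finite orbit in its metric-functional boundary. Their \emph{weak gap conjecture} asserts that this happens for all infinite groups of small growth. The difficulty is to obtain such an object from the growth hypothesis alone.

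We do this for growth $\exp((\log r)^A)$ with $A$ arbitrary, see Theorem \ref{thm:main}. We do not reach growth $\exp(r^\alpha)$ for any $\alpha>0$, so both conjectures remain open in full. Our proof relies on the classification of finite simple groups.

Let us describe the obstacle. A group of growth $\exp((\log r)^A)$ turns out to act approximately, at scale $r$, on a Euclidean space of dimension $D\approx(\log r)^{A-1}$. One would like to find a non-trivial element whose rotation part is close to the identity. The pigeonhole principle in $O(D)$ provides such an element only at length exponential in $D$, and for $A>2$ this is far beyond the scale $r$.

We count conjugates instead. If an element nearly fixes $m$ dimensions, then many of its conjugates must coincide, so its centralizer grows like an $m$-dimensional group. An abelian group of that size contains an element which nearly fixes $2m$ dimensions, because one angle controls a whole plane. Hence $m$ can be doubled, provided that centralizers are close to abelian. The proof has four parts:
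\begin{itemize}
\item A variational argument produces an approximate action that is also proper (Section \ref{scn:models}).
\item By induction, subgroups of much smaller growth are close to abelian (Section \ref{scn:reps}).
\item The doubling argument treats groups in which all centralizers are small (Section \ref{scn:core}).
\item Passing to centralizers at generic points, and then to a quotient, reduces the general case to that one (Section \ref{scn:proof}).
\end{itemize}

Several ingredients adapt known ideas. Section \ref{scn:models} combines the entropy bound for harmonic functions \cite{EK,BDKY,Ozawa} with a determinant argument in the style of Kleiner \cite{Kleiner}. It plays the role of the Gleason lemmas in \cite{BGT}. Shrinking commutators and counting conjugacy classes both go back to proofs of Jordan's theorem, compare \cite{LP}. Lemma \ref{lem:few} rests on the idea of Alon and Roichman \cite{AR}, and Proposition \ref{prop:jordan} is a local version of the usual argument with the generalized Fitting subgroup. The averaging in Lemma \ref{lem:commuting} is related to \cite{BM}, and the coordinates of Section \ref{scn:core} resemble the strainers of \cite{BGP}.

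\section{Background}

\subsection{The growth gap}

We call a subset $X$ of a group \textbf{symmetric} if it is finite, $X=X^{-1}$ and $1\in X$. Then $X^R$ is the ball of radius $R$ in the Cayley graph of $\IP X$. For $h\ge1$ put
\[ W(h)=C_0\exp\big((\log h)^{9/10}\big), \]
where $C_0$ is a sufficiently large absolute constant. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ be symmetric and $h\ge1$. If $|X^R|\le e^h$ for some $R$ with $\log R\ge3W(h)$, then $\IP X$ is virtually nilpotent.

In particular, there is an absolute constant $R_0$ such that if $\IP X$ is not virtually nilpotent, then
\[ |X^R|\ge\exp\Big((\log R)^{\frac12(\log\log R)^{1/9}}\Big)\qquad\text{for all }R\ge R_0 . \]
\end{theorem}

An infinite finitely generated virtually nilpotent group has a virtual homomorphism. So the result of \cite{RY} quoted above gives:

\begin{corollary}
An infinite finitely generated group of growth at most $\exp((\log r)^A)$, for some $A$, has a Banach metric whose metric-functional boundary contains a finite orbit.
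\end{corollary}

\subsection{Short normal subgroups}

Our induction requires a statement that also has content for finite groups.

\begin{definition}
Let $X\ne\{1\}$ be symmetric. A non-trivial normal subgroup of $\IP X$ is \textbf{$R$-short} if it is contained in $X^R$, or if it is abelian and generated by a subset of $X^R$. The pair $(X,R)$ is \textbf{bad} if there is no such subgroup.
\end{definition}

\begin{theorem}\label{thm:short}
If $h\ge1$, $|X^R|\le e^h$ and $\log R\ge W(h)$, then $(X,R)$ is not bad.
\end{theorem}

Theorem \ref{thm:short} is proved in Section \ref{scn:proof}. Theorem \ref{thm:main} is deduced from it in Section \ref{scn:normal}. Applying it to a simple group gives:

\begin{corollary}\label{cor:diam}
A non-abelian finite simple group $G$ has diameter at most $\lceil\exp(W(\log|G|))\rceil$ with respect to every generating set.
\end{corollary}

Babai's conjecture predicts the bound $(\log|G|)^{O(1)}$. Results stronger than Corollary \ref{cor:diam} are known for alternating groups \cite{HS} and for groups of bounded rank. For classical groups of rank $n$ over a fixed field, the bound in \cite{HMPQ} is $\exp(O(n\log^2n))$, and Corollary \ref{cor:diam} gives $\exp(n^{o(1)})$.

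\subsection{Tools and conventions}

Besides textbook material we use the following results.
\begin{enumerate}
\item[(F1)] Let $\rho$ map a finite group to $U(v)$, with $\|\rho(gh)-\rho(g)\rho(h)\|\le\eps$ for all $g,h$. If $\eps$ is below an absolute constant, then $\rho$ is uniformly within $O(\eps)$ of a representation \cite{Kazhdan}.
\item[(F2)] For $v\ge71$, a finite subgroup of $GL_v(\mathbb C)$ has an abelian normal subgroup of index at most $(v+1)!$ \cite{Collins}. Hence the bound $(v+72)!$ holds for all $v$.
\item[(F3)] Every element of a finite quasisimple group is a product of two commutators \cite{LOST}.
\item[(F4)] The Sylow $2$-subgroups of a non-abelian finite simple group are neither cyclic nor generalized quaternion. If they are dihedral of order at least $4$, then the group is $A_7$ or $PSL_2(q)$ with $q$ odd. (These are theorems of Burnside, Feit--Thompson, Brauer--Suzuki and Gorenstein--Walter, see \cite{Gor}.) For odd $q>9$, a non-trivial complex projective representation of $PSL_2(q)$ has degree at least $(q-1)/2$.
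\item[(F5)] The average of $t$ independent copies of a random $N\times N$ unitary matrix is within $\frac1{20}$ of its mean, in operator norm, with probability at least $1-2Ne^{-ct}$. Here $c>0$ is absolute \cite{Tropp}.
\item[(F6)] A non-zero algebraic integer of degree at most $k$ which is not a root of unity has a conjugate of modulus at least $1+1/(30k^2\log 6k)$ \cite{BM}.
\end{enumerate}

Throughout, $H$ is larger than a suitable absolute constant, and $\lambda=\log H$. Implied constants are absolute, and $o(1)$ refers to $H\to\infty$. We do not indicate the rounding of large parameters to integers. We write $g^x=x^{-1}gx$, and $C(\cdot)$ denotes a centralizer.

\subsection{Open questions}

Our induction loses a power of $\log h$ in $\log R$ at each step, and this limits the function $W$.

\begin{question}
Does Theorem \ref{thm:short} hold with $W(h)=O(1+\log h)$? This would imply Babai's conjecture, and the gap conjecture with some positive exponent.
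\end{question}

\begin{question}
Can the classification be removed from the proof of Theorem \ref{thm:main}?
\end{question}

\section{Normal subgroups with short generators}\label{scn:normal}

If $g_i\notin\IP{g_1,\dots,g_{i-1}}$ for each $i\le k$, then the $2^k$ products $g_1^{e_1}\cdots g_k^{e_k}$ with $e_i\in\{0,1\}$ are distinct. We refer to this as \emph{counting subproducts}.

\begin{lemma}\label{lem:closure}
Let $X$ be symmetric and $T\subset\IP X$. Suppose that the products of at most $2H$ conjugates $t^x$, with $t\in T$ and $x\in X^{2H}$, take at most $e^H$ values. Then fewer than $2H$ of these conjugates generate the normal closure of $T$.
\end{lemma}

\begin{proof}
Choose $g_1,g_2,\dots$ successively, each outside the subgroup generated by its predecessors, and each either in $T$ or an $X$-conjugate of a predecessor. By counting subproducts, the process stops in fewer than $2H$ steps. The resulting subgroup contains $T$ and is normalized by $X$.
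\end{proof}

The derived subgroup of a normal subgroup $\IP T$ is the normal closure of the commutators of elements of $T$. So Lemma \ref{lem:closure} can be applied along a derived series.

\begin{lemma}\label{lem:upgrade}
Let $N\lhd G=\IP X$, with $X$ symmetric and $|X^{H^5}|\le e^H$. Suppose that $1\ne B_0\lhd N$, where $B_0$ is contained in $X$, or is abelian and generated by a subset of $X$.

Then $N$ contains a non-trivial subgroup $B\lhd G$ of one of two kinds: either $B$ is abelian and generated by a subset of $X^{H^5}$, or $B\subset X^{H^5}$ is a direct product of non-abelian simple groups.
\end{lemma}

\begin{proof}
If $B_0\subset X$, replace it by a minimal normal subgroup of $N$ inside it. It is then abelian or a direct product of non-abelian simple groups. By Lemma \ref{lem:closure}, its normal closure $B_1$ in $G$ is generated by fewer than $2H$ subgroups $B_0^x\lhd N$, with $x\in X^{2H}$.

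If $B_0$ is non-abelian, distinct conjugates commute, and we take $B=B_1$. If $B_0$ is abelian, Fitting's theorem shows that $B_1$ is nilpotent of class at most $2H$. So its derived length is at most $\log_2(2H)+1$. Passing to a derived subgroup changes the length of the generators from $r$ to at most $4r+4H$. Hence all terms of the derived series have generators of length $O(H^3)$, and we take the last non-trivial term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:short}]
We may assume that $G=\IP X$ is infinite, so that $h\ge\log R$ is large. Put $R_1=e^{W(h)}\ge h^{10}$. Applying Theorem \ref{thm:short} to successive quotients gives normal subgroups $1=B_0<B_1<\cdots$ with $B_{i+1}/B_i$ being $R_1$-short in $G/B_i$. By counting subproducts, the series reaches $G$ in fewer than $2h$ steps. Thus $G$ is virtually polycyclic.

Let $A\cong\Z^k$ be an abelian factor of the series, modulo its torsion. Counting subproducts gives $k<2h$. We claim that every irreducible constituent of $A\otimes\mathbb C$ has finite image. Granting this, a finite index subgroup of $G$ acts unipotently on each such $A$ and trivially on all the finite factors, so it is nilpotent.

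By the Lie--Kolchin and Clifford theorems, a constituent is induced from a representation with finite projective image, of a subgroup $G_1$ of index at most $k$. If the image is infinite, then the determinant of this representation of $G_1$ has infinite image. Since $G_1$ is generated by elements of $X^{2k}$, one of these has an eigenvalue on $A$ which is not a root of unity.

By (F6), some $g\in X^{4h^5}$ then has an eigenvalue $\zeta$ on $A$ with $|\zeta|\ge2$. Choose $b\in X^{R_1}$ representing an element of $A$ on which the corresponding eigenfunctional is non-zero. The sums $\sum e_i\zeta^i$ with $e_i\in\{0,1\}$ are distinct, so the products $\prod_{i\le2h}(b^{e_i}g)$ are distinct. They lie in $X^R$, and $2^{2h}>e^h$, a contradiction.

The second assertion follows by taking $h=\log|X^R|$.
\end{proof}

\section{Euclidean models}\label{scn:models}

\subsection{Basic properties}

\begin{definition}
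A \textbf{model} of dimension $D$ and error $\eps$ consists of a symmetric set $U$ with $|U|\le e^H$, called its domain, and an isometry $gp=\rho(g)p+b(g)$ of $\R^D$ for each $g\in U$, such that:
\begin{enumerate}
\item[(M1)] If $g,h,gh\in U$, then $\|\rho(gh)-\rho(g)\rho(h)\|\le\eps$ and $|b(gh)-b(g)-\rho(g)b(h)|\le\eps$.
\item[(M2)] If $g,h\in U$ and $|b(g)|,|b(h)|\le H$, then $gh\in U$.
\end{enumerate}
The model is \textbf{discrete} if $\|\rho(g)-1\|\ge\frac1{100}$ for all $g\ne1$ in $U$. We write
\[ \Gamma(q,r)=\{g\in U:|gq-q|\le r\}. \]
\end{definition}

All our models have $\eps=o(1)$. We only use points of norm $O(1)$ and radii between $\eps^{1/3}$ and $O(1)$. In this range, a product of $k$ elements of $\Gamma(q,r)^{\pm1}$ lies in $\Gamma(q,2kr)$. Covering a ball by smaller balls gives
\begin{equation}\label{eq:cover}
|\Gamma(q,s)|\le O(s/r)^D\,|\Gamma(q,r)|\qquad(r\le s).
\end{equation}
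The next lemma says that an average point is almost fixed by nearly as few elements as any given point.

\begin{lemma}\label{lem:average}
For $r\le s$, the average of $|\Gamma(p,r)|$ over $p\in B(q,s)$ is at most $e^{O(D)}|\Gamma(q,r)|$.
\end{lemma}

\begin{proof}
We omit errors $O(\eps)$ in distances and their squares, since they are $o(r^2)$. Take a maximal family $y_1,\dots,y_N\in B(q,s)$ with $|gy_i-y_j|>r$ for all $g\in U$ and $i\ne j$. Replace each $y_i$ by a point of $Uy_i$ nearest to $q$.

Each $p\in B(q,s)$ is within $r$ of some $g_0y_i$. For $h\in\Gamma(p,r)$ it is then within $2r$ of $hg_0y_i$, and $hg_0\in\Gamma(q,5s)$. Therefore
\[ \int_{B(q,s)}|\Gamma(p,r)|\,dp\le N\,|\Gamma(q,5s)|\vol B(0,3r). \]

Now consider the midpoints $\frac12(gq+gy_i)\in B(q,6s)$, for $g\in\Gamma(q,5s)$. The point $gy_i$ is at least as close to $gq$ as to $g'q$, and similarly for $g'y_j$. Hence $\IP{gq-g'q,gy_i-g'y_j}\ge0$. If two midpoints are within $r/4$, it follows that both of these vectors have length at most $r/2$. So $i=j$ and $g^{-1}g'\in\Gamma(q,r)$. Thus $N|\Gamma(q,5s)|\le O(s/r)^D|\Gamma(q,r)|$, which proves the lemma.
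\end{proof}

\subsection{Construction of models}

\begin{proposition}\label{prop:model}
Let $X$ be symmetric, with $|X^R|\le e^H$ and $\lambda^4\le\log R\le H$. There is a function $d:\IP X\to[0,\infty)$ with $d(1)=0$, $d(g^{-1})=d(g)$ and $d(gh)\le d(g)+d(h)$, such that:
\begin{enumerate}
\item[(a)] $d\le\frac12$ on $X$, and $\{d\le R/H^3\}\subset X^R$.
\item[(b)] The set $\{d\le H^2\}$ is the domain of a model of dimension at most $\lambda^2H/\log R$ and error $\eps=R^{-1/\lambda^2}$, in which $\big||b(g)|-d(g)\big|\le\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step I.} We construct an almost harmonic cocycle. Let $G=\IP X$ act on real $\ell^2(G)$ by left translation, and put $\eta=H^7/R$. For a unit vector $\xi$ let $\beta(g)=(g\xi-\xi)/\eta$, so that $\beta(gh)=\beta(g)+g\beta(h)$. Define
\[ \Phi(\xi)=1000H\sum_{g\notin X^{R/2}}\xi(g)^2+\log\sum_{x\in X}e^{H^{10}|\beta(x)|^2}-\log\sum_{g\in X^R}e^{-|\beta(g)|^2}. \]
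The last logarithm lies in $[0,H]$. The function $f(g)=(e^{-4H|g|_X/R}-e^{-2H})_+$ is supported in $X^{R/2}$, and $\|xf-f\|=O(H/R)\|f\|$ for $x\in X$. So $\Phi(f/\|f\|)\le H+1$. By Ekeland's variational principle there is a unit vector $\xi$ with $\Phi(\xi)\le H+1$ at which the tangential gradient of $\Phi$ has norm at most $1$. Fix this $\xi$, and set $d=H^4|\beta|$.

The first two terms of $\Phi(\xi)$ are each at most $2H+1$. The second term gives $d\le\frac12$ on $X$. The first shows that if $\|g\xi-\xi\|\le1$, then $gX^{R/2}$ meets $X^{R/2}$. This proves (a).

Let $\nu'$ on $X$ and $\nu$ on $X^R$ be the probability measures proportional to the summands in the two logarithms. Both are symmetric, and $\sum\nu(g)|\beta(g)|^2\le H$. The gradient of $\Phi$ is
\[ -\frac4\eta\sum_g(\nu+H^{10}\nu')(g)\beta(g)+O(H). \]
Its radial component is $O(H)$, because $\IP{\beta(g),\xi}=-\eta|\beta(g)|^2/2$. So the sum has norm $O(H\eta)$. Restrict $\nu+H^{10}\nu'$ to $\{|\beta|\le H\}$, which discards mass at most $e^{H-H^2}$, and normalize. We obtain a symmetric probability measure $\mu$ on $\{|\beta|\le H\}$, with $\mu\ge H^{-11}\nu$ on that set and $|\sum\mu(g)\beta(g)|\le\eta$.

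{\bf Step II.} We compare covariance with entropy. Define finite rank positive operators by
\[ Q=\sum_g\mu(g)\,\beta(g)\otimes\beta(g),\qquad S_k=\sum_{i<k}\mathcal P^iQ,\qquad\text{where }\ \mathcal PT=\sum_g\mu(g)\,gTg^{-1}. \]
Then $\tr S_k\le kH^2$, and
\begin{equation}\label{eq:HS}
\sum_g\mu(g)\|gS_kg^{-1}-S_k\|_{HS}^2=2\IP{Q-\mathcal P^kQ,S_k}\le2kH^4 .
\end{equation}
For $k\le R^{1/10}$, the mean of $\beta$ under $\mu^{*k}$ has norm at most $k\eta$, and its second moment is $S_k+O(k^2H\eta)$. Also $\mu^{*k}$ is supported in $X^R$, so its entropy $h_k$ is at most $H$. Recall that $h_{k+1}-h_k$ is non-increasing, and that it is the $\mu$-average of the relative entropy $I_k(g)$ of $g\mu^{*k}$ with respect to $\mu^{*(k+1)}$.

Put $n=\log R/(100\lambda)$ and $y_*=e^{-n/2}$. For $0\le j\le n$ let
\[ K_j=(4H^4)^{2n-j},\qquad T_j=S_{K_j}/K_j,\qquad F_j(y)=\log\det(1+T_j/y). \]
We claim that there are $\delta_j\ge0$ with $\sum_j\delta_j=O(H)$ such that, if $j<n$, $y\ge y_*$ and $F_j(y)\le H^3$, then
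\begin{equation}\label{eq:CR}
\tr\big(Q(T_j+y)^{-1}\big)\le\delta_j\qquad\text{and}\qquad\tr\big(T_{j+1}(T_j+y)^{-1}\big)\le\delta_j .
\end{equation}

Write $K=K_j$ and $K'=K_{j+1}$. The function $k\mapsto\log\det(1+S_k/(Ky))$ increases by at most $H^3$ on $[K/2,K]$. So there is $k\in[K/2,K-K']$ for which its increment from $k$ to $k+K'$ is at most $\log2$. With $A=S_k+Ky$, this gives
\begin{equation}\label{eq:incr}
\tr\big((S_{k+K'}-S_k)A^{-1}\big)\le1 .
\end{equation}

For $g$ in the support of $\mu$ let $s_g=\IP{\beta(g),A^{-1}\beta(g)}\le H^2/(Ky)$. Suppose that $\|gS_kg^{-1}-S_k\|\le Ky$. Then $f=\IP{\beta(\cdot),A^{-1}\beta(g)}$ has second moment $O(s_g)$ under both $p=g\mu^{*k}$ and $p'=\mu^{*(k+1)}$, and its two means differ by $s_g+O(K\eta)$. Since $\sum(\sqrt p-\sqrt{p'})^2\le I_k(g)$, Cauchy--Schwarz gives
\[ \Big|\sum(p-p')f\Big|^2\le2I_k(g)\sum(p+p')f^2 . \]
Hence $s_g=O(I_k(g)+K\eta)$. By \eqref{eq:HS}, the remaining $g$ have measure at most $2H^4/(Ky^2)$. As $e^{10n}\le K\le R^{1/10}$, averaging over $g$ yields
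\[ K\tr(QA^{-1})=O\big(1+K(h_{k+1}-h_k)\big)=O(1+h_{K/2}-h_{K/4}). \]
These bounds sum to $O(H)$ over $j$.

Next let $A_g=A^{-1/2}gAg^{-1}A^{-1/2}$. This operator has determinant $1$, so summing over its eigenvalues gives $\tr(A_g-1)=\sum(a-1-\log a)\ge\frac12\|A_g\|-1$. For $i\le K'$ we have $\mathcal P^iS_k\le S_{k+K'}$. Thus \eqref{eq:incr} shows that $\|A_g\|$ has mean at most $4$ under $\mu^{*i}$. Since $g^{-1}A^{-1}g\le\|A_g\|A^{-1}$, we get $\tr(\mathcal P^iQ\cdot A^{-1})\le4\tr(QA^{-1})$. Together with $A\le K(T_j+y)$, this proves \eqref{eq:CR}.

{\bf Step III.} We show that some $T_j$ is close to an operator of small rank. Let $k_0=C_1H/n$, with $C_1$ a large absolute constant. Let $G_j$ be the minimum of $F_j(y)+k_0\log y$ over $y\in[y_*,H^2]$, attained at $y_j$. Testing $y=H^2$ gives
\[ -k_0n/2\le G_j\le1+2k_0\lambda,\qquad F_j(y_j)\le k_0n\le H^3 . \]
By concavity of $\log\det$ and \eqref{eq:CR},
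\[ F_{j+1}(y_j/4)\le\log\det\big(1+(T_j+4T_{j+1})/y_j\big)\le F_j(y_j)+4\delta_j . \]
So if $y_j\ge4y_*$, then $G_{j+1}\le G_j+4\delta_j-k_0\log4$. For large $C_1$ this cannot hold for all $j<n$. Fix $j<n$ with $y_j<4y_*$.

Each eigenvalue of $T_j$ above $\sqrt{y_*}$ contributes at least $n/5$ to $F_j(y_j)$, so there are at most $5k_0$ of them. Hence the spectrum of $T_j$ has a gap of width $\sqrt{y_*}/H$ inside $[\sqrt{y_*},2\sqrt{y_*}]$. Let $\Pi$ be the spectral projection above this gap, and put
\[ e(g)=\|g\Pi-\Pi g\|^2+|(1-\Pi)\beta(g)|^2 . \]
By \eqref{eq:HS} and the first inequality in \eqref{eq:CR}, $\sum\mu(g)e(g)\le H^{O(1)}\sqrt{y_*}$.

{\bf Step IV.} We extend this bound to every $g$ with $d(g)\le H^2$, that is, with $|\beta(g)|\le H^{-2}$. The elements $h$ with $|\beta(h)|\le H/2$ carry most of $\nu$, and they satisfy $\nu(gh)\ge\nu(h)/2$. So one of them has $e(h)+e(gh)\le H^{O(1)}\sqrt{y_*}$. Since $g=(gh)h^{-1}$ and $\beta(g)=\beta(gh)-g\beta(h)$, we get $e(g)\le H^{O(1)}\sqrt{y_*}$.

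On the range of $\Pi$, let $\rho(g)$ be the orthogonal polar part of $\Pi g\Pi$, and let $b(g)=H^4\Pi\beta(g)$. The dimension is at most $5k_0$, and all errors are at most $H^{O(1)}e^{-n/8}$. Condition (M2) follows from the subadditivity of $d$. This proves (b).
\end{proof}

\subsection{Discrete models}

\begin{proposition}\label{prop:discrete}
Let $(X,R)$ be bad, with $|X^R|\le e^H$ and $\log R\ge\lambda^5$. There is a discrete model with domain in $X^R$, of dimension at most $2\lambda^2H/\log R$ and error at most $R^{-1/(2\lambda^2)}$. Moreover, $\Gamma(0,1)\supset Y^{R_1}$ for a bad pair $(Y,R_1)$ with $R_1=R^{1/\lambda^3}$.
\end{proposition}

\begin{proof}
Choose a bad pair $(Y,R')$ with $Y^{R'}\subset X^R$ and $R'$ maximal. Then $R\le R'\le e^H$, since otherwise $Y^{R'}=\IP Y$. Note that $(Y,R_1)$ is also bad. Apply Proposition \ref{prop:model} to $Y^{R_1}$ with radius $R_2=R'/R_1$, and restrict the model to $\{d\le3H\}$. Only discreteness needs proof.

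Suppose that $g\ne1$, $d(g)\le3H$ and $\|\rho(g)-1\|<\frac1{100}$. Let the \emph{size} of an element $x$ be the distance from the identity of the matrix
\[ \begin{pmatrix}\rho(x)&b(x)/(1000H)\\0&1\end{pmatrix}. \]
Then $g$ has size at most $\frac1{50}$. Up to errors $O(\eps)$, conjugation by $Y^{2H}$ multiplies size by at most $1.01$, and a commutator of two elements of size at most $s\le\frac1{40}$ has size at most $3s^2$.

Apply Lemma \ref{lem:closure} along the derived series of the normal closure of $g$ in $\IP Y$. Its hypothesis holds by Proposition \ref{prop:model}(a). Every term has generators in $Y^{R'}$, and eventually a term $N$ is generated by a symmetric set $Y'$ on which $d=O(H\eps)$. If $N=1$, the last non-trivial term is $R'$-short, which is impossible.

So $N\ne1$. On $X'=Y\cup(Y')^{2R'}$ we have $d\le R_2/H^8$, and therefore $(X')^{H^5}\subset Y^{R'}$. By the maximality of $R'$, the pair $(Y',2R')$ is not bad. Lemma \ref{lem:upgrade}, applied to $X'$ and $N$, now shows that $(Y,R')$ is not bad, a contradiction.
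\end{proof}

\section{Approximate representations}\label{scn:reps}

In this section and the next, $u$ is a parameter with $\lambda^{10}\le u\le H$. For $\sigma\in U(v)$ define
\[ \vphi(\sigma)=-\tfrac12\log\det\big((\sigma-1)^*(\sigma-1)+e^{-2u}\big). \]
Thus $\vphi/u$ is a weighted count of the eigenvalues close to $1$. We have $\vphi\le vu$ and $|\vphi(\sigma)-\vphi(\sigma')|\le ve^u\|\sigma-\sigma'\|$. If $z\in(1-e^{-u},1)$ solves $(1-z)^2=ze^{-2u}$, then
\begin{equation}\label{eq:phi}
e^{\vphi(\sigma)}=z^{v/2}\,|\det(1-z\sigma)|^{-1}.
\end{equation}

\begin{definition}
An \textbf{$m$-representation} of a symmetric set $\Omega$ is a map $\rho:\Omega^{10}\to O(v)$, with $v\le H$, such that:
\begin{itemize}
\item $\|\rho(gh)-\rho(g)\rho(h)\|\le e^{-10u}$ whenever $g,h,gh\in\Omega^{10}$;
\item $\|\rho(g)-1\|\ge\frac1{200}$ and $\vphi(\rho(g))\le mu$ for all $g\ne1$.
\end{itemize}
\end{definition}

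In the next three lemmas, $\rho$ is an $m$-representation of $\Omega$, with $m\ge0$. We use the following observation twice. A finite set of vectors contains a basis of its span in which all its members have coefficients of modulus at most $1$: take a basis of maximal volume.

\subsection{Centralizers}

Put $\Lambda=e^{\lambda^3}$.

\begin{lemma}\label{lem:few}
Let $Y$ be symmetric with $Y^\Lambda\subset\Omega$, and let $S\subset\Omega$. If each element of $Y^\Lambda$ has at most $M$ conjugates by elements of $S$, then $S$ meets at most $M^{\lambda^3}$ right cosets of $C(Y)$.
\end{lemma}

\begin{proof}
It suffices to find at most $\lambda^3$ elements of $Y^\Lambda$ such that any $x\in\Omega^2$ commuting with them centralizes $Y$.

Choose a symmetric $Y_0\subset Y$ of size $O(H^2)$ such that $\rho(Y_0)$ spans $\rho(Y)$ with coefficients at most $1$. Let $T_g$ denote conjugation by $\rho(g)$, acting on matrices with the Hilbert--Schmidt norm. Let $P$ be the average of $\frac12+\frac14(T_y+T_y^*)$ over $y\in Y_0$. For a lazy random word $w$ of length $N$ in $Y_0$, the mean of $T_w$ is $P^N+O(Ne^{-10u})$.

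Put $N_j=H^{30j}$, and let $\Pi_j$ be the spectral projection on which $1-P\le10/N_j$. For each $1\le j\le10\lambda$, sample $O(\lambda)$ words of length $N_j$. For such a word, the mean of $\|(T_w-1)\Pi_{j+1}\|_{HS}^2$ is $O(H^{-28})$. By Markov's inequality and (F5), we can choose the samples so that $\|(T_w-1)\Pi_{j+1}\|\le H^{-10}$ for each of them, and so that the average of $T_w$ over the $j$-th sample is within $\frac1{10}$ of $P^{N_j}$.

Let $x$ commute with all the sampled words, and put $\Xi_j=(1-\Pi_j)\rho(x)$. Each word in the $j$-th sample moves $\Xi_{j+1}$ by at most $H^{-9}$. Hence
\[ \tfrac9{10}\|\Xi_j\|\le\|(1-P^{N_j})\Xi_{j+1}\|\le\tfrac1{10}\|\Xi_{j+1}\|+H^{-9}. \]
Iterating gives $\|\Xi_1\|=O(H^{-9})$. So $\rho(x)$ commutes with $\rho(Y_0)$ up to $O(H^{-9})$, and with $\rho(Y)$ up to $O(H^{-7})$. For $y\in Y$ this gives $\|\rho([x,y])-1\|<\frac1{200}$, so $[x,y]=1$.
\end{proof}

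\subsection{Commuting sets and finite subgroups}

The constant $0.55<1$ in the next lemma is the source of the doubling described in the introduction.

\begin{lemma}\label{lem:commuting}
Let $\mathcal A\subset\Omega^3$ consist of pairwise commuting elements. Then $\log|\mathcal A|\le(0.55m+2)u$. If all elements of $\mathcal A$ are $\Omega$-conjugates of one element of $\Omega$, then $|\mathcal A|\le H^{2m+5}$.
\end{lemma}

\begin{proof}
{\bf Step I.} We diagonalize approximately. Among the Hermitian real and imaginary parts of the matrices $\rho(a)$, choose $A_1,\dots,A_p$ with $p\le H^2$ spanning the others with coefficients at most $1$. They commute up to $O(e^{-10u})$. Choose an orthonormal basis $(e_j)$ of $\mathbb C^v$ which maximizes $\sum_ix_i^2$, where $x_i=\tr(A_iN)$ and $N=\sum_jj\,e_je_j^*$. Put $B=\sum x_iA_i$.

For any other basis, maximality gives $|x'-x|^2\le2\tr(B(N-N'))$. Rotate $e_j,e_l$ through a small angle, with an arbitrary phase. To first order the inequality shows that $B$ is diagonal. To second order it gives $|(A_i)_{jl}|^2\le|B_{jj}-B_{ll}|$ for $j\ne l$. Therefore
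\[ |(A_i)_{jl}|^3\le\|BA_i-A_iB\|\le H^{O(1)}e^{-10u}. \]
So each $\rho(a)$ is within $e^{-3u}$ of a diagonal unitary matrix. Denote its entries by $\chi_j(a)$.

{\bf Step II.} Put $k=\lceil1.01m\rceil+1$, and let $J$ be a set of at least $\min(k,v)$ indices. Suppose that on $\mathcal B\subset\mathcal A$, each $\chi_j$ with $j\in J$ varies by at most $e^{-u}$. We claim that $|\mathcal B|\le H^3$.

If $J$ contains all indices, then $|\mathcal B|\le1$. Otherwise $|J|\ge k$. For a scalar $\zeta$ of modulus $1$, \eqref{eq:phi} reads $\vphi(\zeta)=\frac12\log z+\operatorname{Re}\sum_{i\ge1}z^i\zeta^i/i$. The series is positive definite, so for every $j$,
\[ \sum_{a\ne a'\in\mathcal B}\vphi\big(\chi_j(a')/\chi_j(a)\big)\ge-e^{-u}|\mathcal B|^2-u|\mathcal B| . \]
For $j\in J$ each summand is at least $u-1$. If $|\mathcal B|>H^3$, summing over $j$ and averaging gives $a\ne a'$ with $\vphi(\rho(a^{-1}a'))\ge k(u-1)-2>mu$. This contradiction proves the claim.

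{\bf Step III.} If $\mathcal A$ consists of conjugates of $x$, then each $\chi_j(a)$ is within $e^{-2u}$ of one of the $v$ eigenvalues of $\rho(x)$. Step II gives $|\mathcal A|\le H^3v^k$, which is the second assertion.

For the first assertion, recall that $\rho(a)$ is real. The vector $\bar e_j$ has inner product at least $v^{-1/2}$ in modulus with some $e_l$, and then $|\chi_l-\bar\chi_j|\le2He^{-3u}$ on $\mathcal A$. Join $j$ to $l$. On a connected component of the resulting graph, one $\chi_j$ determines all the others to within $e^{-2u}$. If the component is a single index, then $\chi_j$ is within $e^{-2u}$ of $\pm1$.

Form $J$ by adding components until $|J|\ge\min(k,v)$. This uses at most $k$ single indices and at most $\lceil k/2\rceil$ larger components. By Step II, $|\mathcal A|\le H^3\,2^k(20e^u)^{\lceil k/2\rceil}$, which is the required bound.
\end{proof}

\begin{lemma}\label{lem:finite}
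A subgroup $E\subset\Omega$ has an abelian normal subgroup of index at most $(v+72)!$. If $E$ is a central product of quasisimple groups, then $|E/Z(E)|\le H^{O(m+1)}$.
\end{lemma}

\begin{proof}
By (F1), $\rho|_E$ is within $O(e^{-10u})$ of a representation, which must be faithful. So (F2) gives the first assertion. In the second assertion, abelian normal subgroups of $E$ are central.

If $E$ contains a Klein four-group, then one of its involutions fixes a subspace of dimension at least $v/3$. Hence $mu\ge vu/3-v-1$, so $v\le4m+1$, and the first assertion suffices.

Otherwise the Sylow $2$-subgroups of $E$ are cyclic or generalized quaternion, and in particular have two generators. By (F4), $E/Z(E)$ is then trivial, $A_7$, or $PSL_2(q)$ with $q\le\max(9,2v+1)$. Its order is $H^{O(1)}$.
\end{proof}

\subsection{Subgroups of smaller growth}

From here on we assume the induction hypothesis:
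\begin{equation}\label{eq:ind}
\text{Theorem \ref{thm:short} holds for all }h<H.
\end{equation}

\begin{proposition}\label{prop:jordan}
Let $1\le h<H$ and $w\ge\max(W(h),\lambda^4)$. Let $Y$ be symmetric and put $\Omega=Y^{e^{2w}}$. If $|\Omega|\le e^h$ and $\Omega$ has an $m$-representation, then
\[ \log|Y|\le(0.6m+3)u. \]
\end{proposition}

\begin{proof}
Put $G=\IP Y$ and $r=5H^6e^w$. All words below have length $e^{w+O(\lambda^3)}$, so they lie in $\Omega$. Call a normal subgroup of $G$ \emph{small} if it is generated by a subset of $Y^r$.

{\bf Step I.} We define three normal subgroups. Let $A$ be a maximal small abelian normal subgroup. Let $M$ be maximal among the small normal subgroups with $[M,M]\le A\le Z(M)$. Finally, consider all $B\lhd G$ such that $A\le Z(B)$, $B\subset Y^rA$, and $B/A$ is a direct product of non-abelian simple groups. Let $E$ be generated by their derived subgroups.

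Each $[B,B]$ is a finite perfect central extension of $B/A$. So $E$ is finite, and it is a central product of quasisimple groups. A commutator in $B$ depends only on classes modulo $A$, so by (F3) each quasisimple factor lies in $Y^{8r}$. Counting subproducts shows that there are fewer than $2H$ factors. Hence $E\subset Y^{16Hr}$.

{\bf Step II.} We show that $Y$ meets at most $e^{(m+1)\lambda^8}$ cosets of $C(ME)$. Let $F$ be $M$ or $E$, and let $Y_F=F\cap Y^{16Hr}$, which generates $F$. Take $x\in Y_F^\Lambda$, and let $S\subset F$ be the set of its $Y$-conjugates.

The set $S$ meets at most $H^{O(m+1)\lambda^3}$ cosets of $Z(F)$. For $F=E$ this is Lemma \ref{lem:finite}. For $F=M$ it follows from Lemmas \ref{lem:few} and \ref{lem:commuting}, because the $M$-conjugates of any element of $M$ commute with each other.

The elements of $S$ in one coset of $Z(F)$ commute. So Lemma \ref{lem:commuting} gives $|S|\le H^{O(m+1)\lambda^3}$. Applying Lemma \ref{lem:few} once more, $Y$ meets at most $H^{O(m+1)\lambda^6}$ cosets of $C(F)$, as required.

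{\bf Step III.} We show that $Y^2\cap C(ME)\subset A$. Let $N\le C(ME)$ be the normal closure of this set. By Lemma \ref{lem:closure} it is generated by a subset of $Y^{5H}$. Suppose that $NA/A\ne1$. Apply \eqref{eq:ind} to $NA/A$ with radius $e^w$, and then apply Lemma \ref{lem:upgrade} in $G/A$ to the image of $Y^{5He^w}$. We obtain $B\lhd G$ with $A<B\le NA$, of one of two kinds. In both cases $B$ centralizes $M$ and $E$.

In the first case $B$ is small and $B/A$ is abelian. Then $MB$ satisfies the conditions defining $M$, so $B\le M$. Hence $B$ is abelian, contradicting the maximality of $A$.

In the second case $B$ is one of the groups used to define $E$. Then $B$ centralizes $[B,B]$, which is impossible because $[B,B]$ maps onto $B/A$.

Thus $Y^2\cap C(ME)$ is a commuting set. Step II and Lemma \ref{lem:commuting} give
\[ \log|Y|\le(m+1)\lambda^8+(0.55m+2)u . \qedhere \]
\end{proof}

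\section{Models with small centralizers}\label{scn:core}

In this section we prove the following bound, still assuming \eqref{eq:ind}.

\begin{proposition}\label{prop:core}
Let $1\le h<H$ and $\max(W(h),\lambda^{10})\le u\le H$. Consider a discrete model of dimension $D\le H$ and error at most $e^{-\lambda^2u}$. Suppose that $|C(a)\cap U|\le e^h$ for every $a\ne1$ in $U$. Then
\[ \log|\Gamma(0,1)|=O(\lambda Du). \]
\end{proposition}

Counting conjugates requires orbits that are nearly dense. We reach this situation by restricting to level sets of invariant functions. All radii in this section are at least $e^{-O(\lambda u)}$. We call a quantity \emph{negligible} if it is at most $e^{-\lambda^2u/2}$, and we write $\vphi(g)$ for $\vphi(\rho(g))$.

\subsection{Charts}

An \textbf{$m$-chart} of radius $r\le1$ at $q$ is a $C^2$ map $F:B(q,r)\to\R^n$, for some $n\ge0$, such that:
\begin{itemize}
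\item the derivative of $F$ at $q$ has orthonormal rows, and the second derivative has norm at most $1/r$;
\item $F(gp)-F(p)$ is negligible whenever $g\in U$ and $p,gp\in B(q,r)$;
\item $\vphi(g)\le(n+m)u$ for all $g\ne1$ in $\Gamma(q,r)$.
\end{itemize}
There is a $D$-chart with $q=0$, $r=1$ and $n=0$.

Given a chart, let $V$ be the kernel of its derivative at $q$. Let $v=\dim V$, and let $P$ be the orthogonal projection onto $V$. Taylor's formula shows that for $s\le r$,
\begin{equation}\label{eq:slice}
|(1-P)(gp-p)|=O(s^2/r)\qquad\text{if }p,gp\in B(q,s).
\end{equation}
Letting $p$ vary, we see that for $s\le r/10$ and $g\in\Gamma(q,s)$,
\[ \rho(g)=1_{V^\perp}\oplus\rho_V(g)+O(s/r), \]
where $\rho_V(g)$ is an orthogonal polar part of $P\rho(g)|_V$. Put
\[ r_1=re^{-20u},\qquad r_2=re^{-22u},\qquad\vphi_V(g)=\vphi(\rho_V(g)). \]
On $\Gamma(q,r_1e^{3u})$ we have $\vphi_V=\vphi-nu+o(1)$. So $\rho_V$ is an $(m+1)$-representation of any symmetric $\Omega$ with $\Omega^{10}\subset\Gamma(q,r_1e^{3u})$.

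\subsection{Counting conjugates}

\begin{lemma}\label{lem:count}
Suppose that there are $N$ points $p_i\in(q+V)\cap B(q,2r_1)$ such that every point of $(q+V)\cap B(q,r_1)$ is within $3r_2$ of some $gp_i$. If $a\in\Gamma(q,r_2)$ and $e^{\vphi_V(a)}\ge N$, then
\[ |C(a)\cap\Gamma(q,20r_1)|\ge\frac{e^{\vphi_V(a)}}{100N}. \]
\end{lemma}

\begin{proof}
Take $q$ as the origin. Put $t=r_1^2e^{-3u}$ and $t'=t/H^2$. On $V$, define
\[ \omega(y)=\exp\Big(-\frac{|\rho_V(a)y-y|^2+e^{-2u}|y|^2}{2t}\Big),\qquad\text{so that}\quad\int_V\omega=(2\pi t)^{v/2}e^{\vphi_V(a)}. \]
Most of this integral comes from $|y|\le r_1$. So for some $p=p_i$, the set $V_p$ of points of $V\cap B(0,r_1)$ within $3r_2$ of $Up$ carries a fraction at least $1/(2N)$ of it.

Let $\mathcal X=\{x\in U:|xp|\le3r_1\}$ and $y_x=P(xp)$. By \eqref{eq:slice}, for $x,x'\in\mathcal X$,
\begin{equation}\label{eq:dist}
|y_x-y_{x'}|=|x^{-1}x'p-p|+O(r_2),\qquad|\rho_V(a)y_x-y_x|=|a^xp-p|+O(r_2).
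\end{equation}
For $s\in\{t,t'\}$, let $\gamma_s$ be the Gaussian density on $V$ with covariance $s$ times the identity, and put
\[ \Theta(s)=\sum_{g\in U}e^{-|gp-p|^2/2s},\qquad k(s)=(2\pi s)^{-v/2}\Theta(s). \]
We have $|U|\le e^H$ and $r_2=e^{-u/2}\sqrt t$. So $\Theta(s)$ changes by a factor $1+o(1)$ if we perturb all the distances by $O(r_2)$, or drop the terms with distance above $H\sqrt s/2$. In particular,
\begin{equation}\label{eq:density}
\sum_{x\in\mathcal X}\gamma_{t'}(y-y_x)\ge\tfrac12k(t')\qquad(y\in V_p).
\end{equation}

We claim that $k(t')\ge k(t)/3$. There is $\varrho\in[H\sqrt t,3H^2\sqrt t]$ such that $\mathcal Y=\Gamma(p,\varrho+H\sqrt t)$ has at most twice as many elements as $\Gamma(p,\varrho)$. The Fourier transform of $\gamma_{t'}-\gamma_t$ is non-negative. Hence
\begin{align*}
(1+o(1))|\mathcal Y|\,k(t')&\ge\sum_{x,x'\in\mathcal Y}\gamma_{t'}(y_x-y_{x'})\\
&\ge\sum_{x,x'\in\mathcal Y}\gamma_t(y_x-y_{x'})\ge(\tfrac12-o(1))|\mathcal Y|\,k(t),
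\end{align*}
which proves the claim. Integrating \eqref{eq:density} against $\omega$ now gives
\[ \sum_{x\in\mathcal X}(\omega*\gamma_{t'})(y_x)\ge\frac{\Theta(t)\,e^{\vphi_V(a)}}{12N}. \]

On the other hand, convolving the two Gaussians shows that $\omega*\gamma_{t'}\le\omega^{1-5/H^2}\le2\omega+e^{-2H}$. Each value of $a^x$ is taken by at most $Z=|C(a)\cap\Gamma(q,20r_1)|$ elements of $\mathcal X$. By \eqref{eq:dist}, the left side is therefore at most $4Z\,\Theta(t)+e^{-H}$. Comparing the two bounds proves the lemma.
\end{proof}

\subsection{Improving a chart}

\begin{lemma}\label{lem:descent}
Given an $m$-chart of radius $r$ at $q$, with $m\ge1000$, there is a $(1-\frac1{400})m$-chart of radius between $re^{-23u}$ and $r_1$, at a point within $3r_1$ of $q$.
\end{lemma}

\begin{proof}
Say that a set of points is \emph{$s$-spread} if $|gz-z'|>s$ for all $g\in U$ and all distinct points $z,z'$ of the set. Consider the balls $(q+V)\cap B(p_0,s)$, with $p_0\in(q+V)\cap B(q,2r_1)$ and $r_2\le s\le r_1$. There are two cases.

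{\bf Case I.} In each such ball, every $\frac s4$-spread set has at most $e^{m/20}$ points.

Start with $(q+V)\cap B(q,r_1)$. Replace each ball by the balls of a quarter of its radius around a maximal spread set, and repeat until the radius is below $r_2$. This takes at most $1.5u$ rounds. By \eqref{eq:slice}, returning to $q+V$ after applying a group element costs $O(r_1^2/r)$ in each round. So the covering hypothesis of Lemma \ref{lem:count} holds with $\log N\le0.075\,mu$.

Suppose that some $a\ne1$ in $\Gamma(q,r_2)$ has $\vphi(a)>(n+0.9m)u$. Let $Y$ be $C(a)\cap\Gamma(q,20r_1)$ together with its inverses. Lemma \ref{lem:count} gives $\log|Y|\ge0.8mu$. But $Y^{e^{2u}}\subset C(a)\cap U$ has at most $e^h$ elements, and $\rho_V$ is an $(m+1)$-representation of it. Proposition \ref{prop:jordan}, with $w=u$, gives $\log|Y|\le(0.6m+4)u$. This is a contradiction. So the restriction of $F$ to $B(q,r_2)$ is a $0.9m$-chart.

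{\bf Case II.} One of these balls contains an $\frac s4$-spread set $\{z_i\}$ with more than $e^{m/20}$ points.

Put $t=s^2/H^2$. For $p\in B(p_0,2s)$ define
\[ F_i(p)=t\log\sum_{g\in U}e^{-|gz_i-p|^2/2t}. \]
Give $g$ the probability proportional to its summand. Then $\nabla F_i(p)$ is the mean of $gz_i-p$, and the Hessian is $\Sigma_i(p)/t-1$, where $\Sigma_i(p)$ is the covariance of $gz_i$. The mean of $|gz_i-p|^2$ is at most $9s^2+2tH+o(s^2)\le10s^2$. So $|\nabla F_i|\le4s$, and the Hessian has norm $O(H^2)$.

The terms with $|gz_i-p|>1$ make up a fraction at most $\exp(-e^u)$ of the sum. Reindexing the other terms shows that $F_i(xp)-F_i(p)=O(e^{-\lambda^2u})$ whenever $p,xp\in B(p_0,2s)$.

By the divergence theorem, the average of $\Delta F_i$ over $B(p_0,s)$ is at most $4D$. So the average of $\tr\Sigma_i$ is at most $5Dt$. Choose $q'\in B(p_0,s)$ at which $\tr\Sigma_i\le10Dt\le(s/100)^2$ for at least half of the indices $i$. For each of these, $\nabla F_i(q')$ is within $s/100$ of some $g_iz_i-q'$. By \eqref{eq:slice} and the spread condition, the corresponding vectors $P\nabla F_i(q')$ are $\frac s6$-separated.

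Let $k=\lfloor m/200\rfloor$. These vectors cannot all lie within $s/24$ of a subspace of dimension $k-1$, since a volume comparison would then bound their number by $97^{k-1}$. Choose $k$ of them spanning the largest volume. Each is at distance at least $s/24$ from the span of the other $k-1$.

Append the corresponding $k$ functions $F_i/s$ to $F$. At $q'$, the derivative of the new map has least singular value at least $H^{-2}$. Compose the map with a matrix of norm at most $H^2$ to make the rows orthonormal. The result is an $(m-k)$-chart at $q'$, of radius $sH^{-O(1)}$.

This step changes the error of invariance from $e$ to at most $H^{O(1)}(e+e^{-\lambda^2u}/s)$. So the error remains negligible through the $O(\lambda)$ steps used below.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:core}]
After $O(\lambda)$ applications of Lemma \ref{lem:descent} we have a $1000$-chart of radius $r\ge e^{-O(\lambda u)}$, at a point $q$ with $|q|\le1$. By \eqref{eq:cover}, it suffices to show that $Y=\Gamma(q,r_1)$ has at most $e^{O(Du)}$ elements. If $v\le1002$, this follows from discreteness.

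Otherwise fix $V_0\le V$ of dimension $1002$. There is $Y'\subset Y$ with $|Y'|\ge e^{-O(Du)}|Y|$ on which the maps $\rho_V(g)|_{V_0}$ agree to within $e^{-3u}$. Thus, for one fixed $\sigma\in O(V)$, we can write
\[ \rho_V(g)=\sigma\cdot(1_{V_0}\oplus\sigma_g)+O(e^{-3u})\qquad(g\in Y'), \]
with $\sigma_g$ orthogonal.

For an orthogonal matrix $\tau$ we have $|\det(1-z\tau)|^{-1}=\sum_{k\ge0}z^k\tr\operatorname{Sym}^k\tau$. Every term is positive definite, and the first term is $1$. By \eqref{eq:phi},
\[ \sum_{g,g'\in Y'}e^{\vphi(\sigma_g^{-1}\sigma_{g'})}\ge\tfrac12|Y'|^2 . \]
The diagonal contributes at most $|Y'|e^{Du}$. If $|Y'|\ge4e^{Du}$, then some $g\ne g'$ satisfy $\vphi(\sigma_g^{-1}\sigma_{g'})\ge-2$. So $\vphi_V(g^{-1}g')\ge1002u-3$, which is impossible for a $1000$-chart. Hence $|Y'|<4e^{Du}$, as required.
\end{proof}

\section{Existence of short normal subgroups}\label{scn:proof}

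In this section we prove Theorem \ref{thm:short}. Suppose it fails. Choose a bad pair $(X,R)$ with $\log R\ge W(H)$, where $H=\log|X^R|$ is as small as possible. Then \eqref{eq:ind} holds. Put $L=W(H)$. Since $X^R\ne\IP X$, we have
\[ C_0\exp(\lambda^{9/10})=L\le\log R\le H . \]
So choosing $C_0$ large makes $H$ large. No estimate below depends on $C_0$.

Put $\alpha_0=1/\lambda$ and $\alpha_k=\exp(-\lambda^{k/9})$ for $1\le k\le6$. By concavity, $W(He^{-y})\le L\exp(-0.9y\lambda^{-1/10})$ for $0\le y\le\lambda$. Hence, for any fixed $c,C>0$ and $0\le k\le5$,
\begin{equation}\label{eq:scales}
\alpha_{k+1}^c=o(\alpha_k^C),\qquad W(H\alpha_{k+1}^c)=o(L\alpha_k^C),\qquad1/L=o(\alpha_6^C).
\end{equation}
Put $\theta=H\alpha_6$.

\subsection{Two models}

Apply Proposition \ref{prop:discrete} to $(X,R)$. We get a discrete model of dimension $D_0\le2\lambda^2H/L$. By \eqref{eq:ind} and \eqref{eq:scales}, it has $\log|\Gamma(0,1)|\ge H\alpha_1$. Let $\Omega$ be $\Gamma(0,1)$ together with its inverses. The rotation parts form a $D_0$-representation of $\Omega$ for $u=\lambda^{10}$. Thus Lemma \ref{lem:few} applies to $\Omega$, and Lemmas \ref{lem:commuting}, \ref{lem:finite} and Proposition \ref{prop:jordan} give:
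\begin{enumerate}
\item[(T1)] A commuting subset of $\Omega$ has at most $e^\theta$ elements. A subgroup contained in $\Omega$ has at most $e^{2\theta}$ elements.
\item[(T2)] Let $Y$ be symmetric with $Y^N\subset\Omega$. If $\log N\ge L\alpha_k^5$ and $\log|Y^N|\le H\alpha_{k+1}^{1/3}$ for some $k\le5$, then $|Y|\le e^\theta$.
\end{enumerate}

We now pass to a smaller scale. Choose a symmetric $X_1$ and an integer $R_1$ with
\[ \log|X_1|\ge H\alpha_2,\qquad X_1^{R_1}\subset\Omega, \]
and $R_1$ maximal. By \eqref{eq:cover} we have $\log R_1\ge L\alpha_1^2$, and by (T1) we have $R_1\le e^H$. Apply Proposition \ref{prop:model} to $X_1$ and $R_1$. From now on $d,\rho,b$ refer to this second model. Its domain lies in $\Omega$, its error is at most $\exp(-L\alpha_1^3)$, and its dimension is at most
\[ D=H/(L\alpha_1^3). \]
The $2R_1$-th power of $\{d\le2H^{-4}\}$ lies in $\Omega$. By the maximality of $R_1$ this set has fewer than $e^{H\alpha_2}$ elements. So \eqref{eq:cover} gives
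\begin{equation}\label{eq:total}
\log|\{d\le6\}|\le2H\alpha_2 .
\end{equation}

Define
\[ n=L\alpha_2^2,\qquad\ell=L\alpha_3^2,\qquad\ell'=L\alpha_4,\qquad\delta=D\alpha_3,\qquad\kappa=H\alpha_4^{1/2}. \]
By \eqref{eq:scales} we have $\ell/\alpha_3=o(n)$, $Dn=o(H\alpha_2)$, $\theta+D\ell'=o(\kappa)$ and $\kappa=o(\delta\ell)$. In this section a quantity is \emph{negligible} if it is at most $\exp(-L\alpha_1^3/2)$.

\subsection{Passing to centralizers}

Let $a_1,\dots,a_j$ be commuting elements with $d(a_i)\le6$, where $j\le1+1/\alpha_3$. Let $K$ be their common centralizer. Let $\Pi_i$ be the spectral projection of $(\rho(a_i)-1)^*(\rho(a_i)-1)$ below a spectral gap of width at least $\exp(-3L\alpha_1^4)$.

These projections commute with each other, and with $\rho(g)$ for $g\in K$ with $d(g)\le4H$, up to $\exp(-L\alpha_1^3+O(L\alpha_1^4))$. So $\Pi_1\cdots\Pi_j$ is similarly close to the orthogonal projection $P_E$ onto a subspace $E$. For such $g$, replace $p\mapsto P_E(gp)$ by a nearby isometry of $E$. Choose an origin in $E$ of norm $O(1)$, and take $e^{-j\ell}$ as the unit of length. Then (M1) holds with negligible error. Every $\Pi_i$ is taken in the second model itself, so these errors do not compound as $j$ increases.

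We call these data a \textbf{stage of index $j$} if the following hold, in the new coordinates and on the domain $K\cap\{d\le3H\}$:
\begin{enumerate}
\item[(S1)] $\dim E\le D-j\delta$.
\item[(S2)] Condition (M2) holds, and every element moving the origin by at most $5$ has $d\le6$.
\item[(S3)] $|\Gamma(p,e^{-3n+3j\ell})|\ge e^{7\theta}$ for all $p\in B(0,1)$.
\end{enumerate}
By \eqref{eq:cover}, the second model gives a stage of index $0$. By (S1), the index is at most $1/\alpha_3$. Fix a stage of maximal index. In what follows $\Gamma$ refers to this stage, and $\rho_E$ denotes its rotation parts.

By (S2), \eqref{eq:total} and (T2), we have $|\Gamma(p,\exp(-L\alpha_1^4))|\le e^\theta$ for all $p\in B(0,1)$. Together with (S3), this gives $r\in[\exp(-L\alpha_1^4),e^{-3n+3j\ell}]$ such that
\begin{equation}\label{eq:bottom}
\min_{p\in B(0,1)}|\Gamma(p,r)|\ge e^{7\theta}>\min_{p\in B(0,1)}|\Gamma(p,r/2)| .
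\end{equation}
Put $r'=re^{\ell'}$ and $\tau=r'e^\ell$, so that $\tau\le e^{-2n}$. By \eqref{eq:cover} and Lemma \ref{lem:average},
\begin{equation}\label{eq:mean}
\int_{B(0,2)}|\Gamma(p,7r')|\,dp\le\tfrac1{10}e^\kappa\vol B(0,1).
\end{equation}

Let $\rk_s(a)$ be the number of singular values of $\rho_E(a)-1$ exceeding $s$. Say that $a$ is \textbf{useful} at $q$ if
\[ a\in\Gamma(q,r'),\qquad\rk_\tau(a)>\delta,\qquad|C(a)\cap\Gamma(q,3\tau)|\ge e^{3\kappa}. \]

\begin{lemma}\label{lem:useful}
The points of $B(0,1)$ at which some element is useful have less than half of its volume.
\end{lemma}

\begin{proof}
Suppose otherwise. Let $\mathcal E_a\subset B(0,1)$ be the set where $a$ is useful, and let $\mathcal T_a=\{p\in B(0,2):|ap-p|\le7r'\}$. Then $\sum_a\vol\mathcal E_a\ge\frac12\vol B(0,1)$, and \eqref{eq:mean} bounds $\sum_a\vol\mathcal T_a$. So some $a$ has $\vol\mathcal E_a\ge e^{-\kappa}\vol\mathcal T_a>0$. We construct a stage of index $j+1$ with $a_{j+1}=a$.

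Choose $\Pi_{j+1}$ using a gap of width $\tau^2/(8H)$ inside $[\tau^2/4,\tau^2/2]$. Up to negligible errors, the new space $E'$ is a subspace of $E$ which is invariant under the centralizer of $a$. The operator $\rho_E(a)-1$ has norm at most $\tau$ on $E'$, and its singular values on $E\ominus E'$ are at least $\tau/3$. As $\rk_\tau(a)>\delta$, condition (S1) holds.

Let $B'$ be the ball of radius $e^{-\ell}=r'/\tau$ in $E'$. Then $\mathcal E_a+B'\subset\mathcal T_a$. By Fubini's theorem there is $q'\in\mathcal T_a$ such that $\mathcal E_a$ has density at least $e^{-\kappa}$ in $q'+B'$. Take the projection of $q'$ as the new origin, so that $q'+B'$ becomes the unit ball.

If $g$ commutes with $a$, then up to a negligible error,
\[ (\rho_E(a)-1)(gq'-q')=(\rho_E(g)-1)(aq'-q'). \]
So the component of $gq'-q'$ in $E\ominus E'$ is $O(e^{-\ell})$. Hence, if $g$ moves the new origin by at most $H$ new units, it moves $q'$ by $O(He^{-\ell})$ old units. It then moves the old origin by at most $5$, so $d(g)\le6$. This gives (S2).

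In the new model, the average of $|\Gamma(p,4\tau e^\ell)|$ over the unit ball is at least $e^{2\kappa}$. By Lemma \ref{lem:average}, its minimum over that ball is at least $e^\kappa$. Since $4\tau e^\ell\le re^{3\ell}$, condition (S3) holds. This contradicts the maximality of $j$.
\end{proof}

\subsection{A generic point}

We first bound conjugacy classes in terms of rank. Suppose that $q\in B(0,1)$ and $|\Gamma(q,7r')|\le e^\kappa$. If $a\in\Gamma(q,r')$ and $r'\le s\le r'e^n$, then
\begin{equation}\label{eq:class}
|\{a^x:x\in\Gamma(q,s)\}|\le e^{2\kappa}(s/r')^{\rk_{3\tau}(a)}.
\end{equation}
Indeed, $\tau s\le r'$. So $\{p\in B(q,s):|ap-p|\le6r'\}$ occupies a fraction at least $e^{-O(D)}(r'/s)^{\rk_{3\tau}(a)}$ of $B(q,s)$. Each conjugate $a^x$ therefore belongs to $\Gamma(p,7r')$ for all $p$ in a subset of $B(q,3s)$ of the same volume. Now \eqref{eq:class} follows from Lemma \ref{lem:average}.

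\begin{lemma}\label{lem:generic}
There are $q\in B(0,1)$ with $|\Gamma(q,7r')|\le e^\kappa$, and a set $\Sigma\subset\Gamma(q,r')$ containing $1$, such that:
\begin{enumerate}
\item[(a)] $\rk_\tau(a)\le20\delta$ for all $a\in\Sigma$.
\item[(b)] If $a,a'\in\Sigma$ and $x\in\Gamma(q,r')$, then each of $a^{-1}$, $aa'$, $a^x$ that lies in $\Gamma(q,r')$ lies in $\Sigma$.
\item[(c)] If $a\in\Gamma(q,r')\setminus\Sigma$, then $|C(a)\cap\Gamma(q,3\tau)|<e^{3\kappa}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:mean}, the bound on $|\Gamma(q,7r')|$ holds on nine tenths of $B(0,1)$.

{\bf Case I.} $|\Gamma(p,\tau)|\ge e^{10\delta\ell}$ for every $p\in B(0,1)$.

By Lemma \ref{lem:useful} we can choose $q$ at which no element is useful. Let $\Sigma=\{a\in\Gamma(q,r'):\rk_\tau(a)\le\delta\}$. Then (a) and (c) hold. An element $g$ as in (b) has $\rk_{3\tau}(g)\le2\delta$. By \eqref{eq:class} it has at most $e^{3\delta\ell}$ conjug(under $\Gamma(q,\tau)$). So $|C(g)\cap\Gamma(q,3\tau)|\ge e^{7\delta\ell}\ge e^{3\kappa}$. Since $g$ is not useful, $g\in\Sigma$.

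{\bf Case II.} $|\Gamma(p,\tau)|<e^{10\delta\ell}$ for some $p\in B(0,1)$.

Lemma \ref{lem:average} gives
\[ \sum_g\vol\{p\in B(0,2):|gp-p|\le\tau\}\le e^{11\delta\ell}\vol B(0,1). \]
Let $k=\rk_\tau(g)$. The image of the unit ball under $\rho_E(g)-1$ contains a $k$-dimensional ball of radius $\tau$. So the set in the sum contains at least $(\tau/6r')^k$ disjoint translates of $\{p\in B(0,1):|gp-p|\le r'\}$. Consequently the latter sets, over all $g$ with $k>20\delta$, cover a fraction at most $e^{-8\delta\ell}$ of $B(0,1)$. Choose $q$ outside them, and let $\Sigma=\Gamma(q,r')$.
\end{proof}

\subsection{A quotient with small centralizers}

\begin{proof}[Proof of Theorem \ref{thm:short}]
We continue with the minimal counterexample, and with $q,\Sigma$ from Lemma \ref{lem:generic}. Let $Y$ be $\Gamma(q,r)$ together with its inverses, and put $R_2=e^{\ell'/2}$. Then $|Y|\ge e^{7\theta}$ by \eqref{eq:bottom}, and $Y^{10\Lambda R_2}\subset\Gamma(q,r')$. Let $N$ be the normal closure of $\Sigma\cap Y^{R_2}$ in $\IP Y$.

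{\bf Step I.} We show that $N$ has few short elements. By Lemmas \ref{lem:closure} and \ref{lem:generic}(b), $N$ has a symmetric generating set $Y_N\subset Y^{2R_2}$ with $Y_N^\Lambda\subset\Sigma$. Put $S=N\cap\Gamma(q,r'e^n)$. By \eqref{eq:class} and Lemma \ref{lem:few}, $S$ meets at most $\exp(\lambda^3(2\kappa+20\delta n))$ cosets of $Z(N)$. By (T1), each coset contains at most $e^\theta$ elements of $S$. Hence
\begin{equation}\label{eq:N}
\log|S|\le H\alpha_3^{1/2}.
\end{equation}
Applying (T2) with $k=2$, we get
\begin{equation}\label{eq:Nsmall}
|N\cap Y^{10R_2}|\le e^\theta .
\end{equation}
In particular, the image $\bar Y$ of $Y$ in $\IP Y/N$ has at least $e^{6\theta}$ elements.

{\bf Step II.} We bound centralizers in the quotient. If $a\in Y^{R_2}\setminus N$, then $a\notin\Sigma$. By Lemma \ref{lem:generic}(c) and (T2) with $k=3$, we have $|C(a)\cap Y^{4R_2}|\le e^\theta$. By \eqref{eq:Nsmall}, the commutators $[a,x]$ with $x\in Y^{2R_2}$ take at most $e^\theta$ values in $N$. Therefore
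\begin{equation}\label{eq:cent}
|C(\bar a)\cap\bar Y^{2R_2}|\le e^{2\theta}\qquad\text{for all }\bar a\ne1\text{ in }\bar Y^{R_2}.
\end{equation}
So each such $\bar a$ has at least $e^{4\theta}$ conjugates by elements of $\bar Y$.

{\bf Step III.} We show that $(\bar Y,R_2)$ is bad. Suppose that $B$ is an $R_2$-short normal subgroup, and take $\bar a\ne1$ in $B\cap\bar Y^{R_2}$. If $B$ is abelian, the $\bar Y$-conjugates of $\bar a$ commute with $\bar a$, contradicting \eqref{eq:cent}.

Otherwise $B\subset\bar Y^{R_2}$, so $|B|\le e^\kappa$. By \eqref{eq:N}, the preimage of $B$ has at most $\exp(\kappa+H\alpha_3^{1/2})$ elements in $\Gamma(q,r'e^n/4)$. Apply (T2), with $k=2$, to the intersection of this preimage with $Y^{R_2}$. We get $|B|\le e^\theta$, which is less than the number of conjugates of $\bar a$.

{\bf Step IV.} Apply Proposition \ref{prop:discrete} to $(\bar Y,R_2)$. We obtain a discrete model with domain in $\bar Y^{R_2}$, of dimension $D_2\le4\lambda^2H/\ell'$ and error at most $\exp(-\ell'/(4\lambda^2))$. By \eqref{eq:ind} and \eqref{eq:scales}, this model satisfies
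\[ \log|\Gamma(0,1)|\ge H\alpha_5 . \]
On the other hand, \eqref{eq:cent} and \eqref{eq:scales} allow us to apply Proposition \ref{prop:core} with $h=2\theta$ and $u=L\alpha_5^2$. It gives
\[ \log|\Gamma(0,1)|=O(\lambda D_2u)=O(\lambda^3H\alpha_5^2/\alpha_4)=o(H\alpha_5). \]
This contradiction completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR} N.~Alon and Y.~Roichman. Random Cayley graphs and expanders. {\em Random Structures Algorithms} 5, 1994.

\bibitem{BDKY} I.~Benjamini, H.~Duminil-Copin, G.~Kozma and A.~Yadin. Disorder, entropy and harmonic functions. {\em Ann. Probab.} 43, 2015.

\bibitem{BM} P.~E. Blanksby and H.~L. Montgomery. Algebraic integers near the unit circle. {\em Acta Arith.} 18, 1971.

\bibitem{BGT} E.~Breuillard, B.~Green and T.~Tao. The structure of approximate groups. {\em Publ. Math. IH\'ES} 116, 2012.

\bibitem{BGP} Yu.~Burago, M.~Gromov and G.~Perelman. A.~D. Alexandrov spaces with curvature bounded below. {\em Russian Math. Surveys} 47, 1992.

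\bibitem{Collins} M.~J. Collins. On Jordan's theorem for complex linear groups. {\em J. Group Theory} 10, 2007.

\bibitem{EMST} S.~Eberhard, E.~Maini, L.~Sabatini and G.~Tracey. Diameter bounds for arbitrary finite groups and applications. arXiv:2604.15303, 2026.

\bibitem{EK} A.~Erschler and A.~Karlsson. Homomorphisms to $\R$ constructed from random walks. {\em Ann. Inst. Fourier} 60, 2010.

\bibitem{Gor} D.~Gorenstein. {\em Finite groups}. Second edition, Chelsea, 1980.

\bibitem{Gri84} R.~I. Grigorchuk. Degrees of growth of finitely generated groups, and the theory of invariant means. {\em Izv. Akad. Nauk SSSR Ser. Mat.} 48, 1984.

\bibitem{Gri90} R.~I. Grigorchuk. On growth in group theory. In {\em Proceedings of the International Congress of Mathematicians}, Kyoto, 1990.

\bibitem{Gromov} M.~Gromov. Groups of polynomial growth and expanding maps. {\em Publ. Math. IH\'ES} 53, 1981.

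\bibitem{HMPQ} Z.~Halasi, A.~Mar\'oti, L.~Pyber and Y.~Qiao. An improved diameter bound for finite simple groups of Lie type. {\em Bull. London Math. Soc.} 51, 2019.

\bibitem{HS} H.~A. Helfgott and \'A.~Seress. On the diameter of permutation groups. {\em Ann. of Math.} 179, 2014.

\bibitem{Kazhdan} D.~Kazhdan. On $\eps$-representations. {\em Israel J. Math.} 43, 1982.

\bibitem{Kleiner} B.~Kleiner. A new proof of Gromov's theorem on groups of polynomial growth. {\em J. Amer. Math. Soc.} 23, 2010.

\bibitem{LP} M.~Larsen and R.~Pink. Finite subgroups of algebraic groups. {\em J. Amer. Math. Soc.} 24, 2011.

\bibitem{LOST} M.~W. Liebeck, E.~A. O'Brien, A.~Shalev and P.~H. Tiep. Commutators in finite quasisimple groups. {\em Bull. London Math. Soc.} 43, 2011.

\bibitem{Ozawa} N.~Ozawa. A functional analysis proof of Gromov's polynomial growth theorem. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} 51, 2018.

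\bibitem{RY} L.~Ron-George and A.~Yadin. Detecting virtual homomorphisms via Banach metrics. arXiv:2408.11543, 2024.

\bibitem{ST} Y.~Shalom and T.~Tao. A finitary version of Gromov's polynomial growth theorem. {\em Geom. Funct. Anal.} 20, 2010.

\bibitem{Tropp} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. {\em Found. Comput. Math.} 12, 2012.

\bibitem{Wilson} J.~S. Wilson. The gap in the growth of residually soluble groups. {\em Bull. London Math. Soc.} 43, 2011.

\end{thebibliography}

\end{document}
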